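\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fix}{fix}

\title{From Negative Lengths to Discounts:\\
Deterministic Markov Decision Processes in $mn^{1/2+o(1)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A deterministic discounted Markov decision process is a shortest path problem in which the $i$th edge of a walk is weighted by $\gamma^i$. The fastest strongly polynomial algorithm known, due to Madani, Thorup and Zwick, takes $O(mn)$ time on a graph with $m$ edges and $n$ vertices. For undiscounted real lengths, the $O(mn)$ bound was broken by Fineman and has since been reduced to $m^{1+o(1)}$. Those algorithms depend on lengths being additive.

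We break the $O(mn)$ bound for the discounted problem. Our algorithm computes the optimal values and an optimal policy exactly in $mn^{1/2+o(1)}$ randomized time, for arbitrary real costs and every $\gamma\in(0,1)$. It extends the recursive sparsification of Quanrud and Tajkhorshid with two new tools. The first finds an $h$-remote set containing almost a $1/h$ fraction of the $k$ negative vertices, where earlier methods found about $\sqrt{kh}$ of them. The second is a parametric search that finds the best discounted cycle through a single negative vertex in almost-linear time.
\end{abstract}

\section{Introduction}

A \emph{deterministic Markov decision process} (DMDP) is given by a directed graph $G=(V,E)$ in which every vertex has an outgoing edge, costs $c:E\to\R$, and a discount factor $\gamma\in(0,1)$. An infinite walk $e_0,e_1,\dots$ costs $\sum_i\gamma^ic(e_i)$, and the \emph{value} of a vertex is the least cost of an infinite walk leaving it. The task is to compute all values and an optimal \emph{policy}, that is, one outgoing edge per vertex such that following these edges attains the values. For $\gamma$ close enough to $1$, an optimal policy leads every vertex to a reachable cycle of minimum mean cost. In this sense the problem contains negative cycle detection.

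Let $m=|E|$ and $n=|V|$. Papadimitriou and Tsitsiklis \cite{PT87} gave a strongly polynomial algorithm. Andersson and Vorobyov \cite{AV06} obtained $O(mn^2)$ time, and Madani, Thorup and Zwick \cite{MTZ10} obtained $O(mn)$ time by a dynamic program of Bellman--Ford type. There has since been much work on exact algorithms for related and more general processes (for example \cite{Ye11,PY15,Kar22,GST26}), but to our knowledge $O(mn)$ has not been improved. High-accuracy solvers such as \cite{JKLS25} do not improve it either. Even with $\gamma=1/2$ and costs in $\{0,1\}$, telling two policies apart can take $\Omega(n)$ bits of precision.

For undiscounted shortest paths with real lengths, $O(mn)$ was likewise the best bound until Fineman \cite{Fin24} obtained $\tilde O(mn^{8/9})$ time. Huang, Jin and Quanrud \cite{HJQ25,HJQ26} refined his framework. Quanrud and Tajkhorshid \cite{QT25} showed that its hop reducers can be turned into sparsifiers for the negative edges, and reached roughly $mn^{0.70}$ on all but very sparse graphs. A second approach, based on adding shortcut edges \cite{LLRZ25,LLZ26,KS26}, led to the $m^{1+o(1)}$ bound of Hair, Li, Li and Zhang \cite{HLLZ26}.

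These results leave open whether Bellman--Ford can be beaten only when lengths add. With a discount, the best walk between two vertices depends on the unknown value at its far end, so a single shortcut edge cannot stand in for it. Moreover, an improving cycle no longer ends the computation, and its limiting value has to be found exactly. We show that sparsification can overcome both obstacles.

\begin{theorem}\label{thm:main}
The values and an optimal policy of a DMDP with real costs and any discount factor $\gamma\in(0,1)$ can be computed by a Las Vegas algorithm that, with high probability, runs in
\[
m\sqrt n\cdot 2^{O(\log^{3/4}n)}=mn^{1/2+o(1)}
\]
time. The same holds if every edge $e$ has an integer duration $1\le\tau(e)\le n^{O(1)}$ and discounts all later costs by $\gamma^{\tau(e)}$.
\end{theorem}

Time counts arithmetic operations and comparisons, and the bound does not depend on the costs or on $\gamma$. On rational inputs all numbers have polynomial encoding length, so the algorithm is strongly polynomial.

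Two new ideas drive the proof. The first is a way to extract \emph{remote} sets of nearly linear size, which lowers the exponent of the recursion in \cite{QT25} to $1/2$. The second is a form of parametric search that does not need a parallel algorithm. It solves the base case of the recursion, a single negative vertex, which without discounts is one call to Dijkstra's algorithm.

Theorem~\ref{thm:main} does not improve on \cite{HLLZ26} for undiscounted lengths. It also does not cover arbitrary, unrelated discount factors on the edges; for these see \cite{CM94,HN94,Kar22}.

\section{High-level overview and techniques}\label{sec:overview}

Reverse all edges. The values are then the greatest solution of the inequalities $x(v)\le c(e)+\gamma x(u)$, one for each edge $e=(u,v)$. We approach this solution from above. We keep an upper bound $\pi$ and a set $N$ of $k$ \emph{negative vertices} such that $\pi$ satisfies every edge that does not enter $N$. An edge entering $N$ is a \emph{hop}. A decrease in $\pi$ can only shrink as it travels along a satisfied edge, so Dijkstra's algorithm can propagate decreases between hops. Thus $\pi$ plays the role of a vertex potential, with the extra restriction that it may never drop below the solution. Progress consists of \emph{neutralizing} a set $U\subseteq N$, by lowering $\pi$ until the edges entering $U$ are satisfied as well.

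A set $U$ is \emph{$h$-remote} if $h$ rounds of relaxing its hops change $\pi$ on only a $1/h$ fraction of the graph. Fineman \cite{Fin24} makes $h$ layered copies of this region, which keeps the size linear. Quanrud and Tajkhorshid \cite{QT25} let a walk return to the first layer only at a random sample of $U$. This leaves about $|U|/h$ negative vertices, and they recurse. The construction copies edges and never summarizes walks, so it is compatible with discounts. The one new difficulty is that an optimal cycle with few hops can miss the sample. Such a cycle lies inside the small region, and we find its values by a second, cheap recursive call (Section~\ref{sec:sparsify}).

Suppose that we can always find an $h$-remote set of size about $k/h$. Up to lower-order factors, the running time then satisfies
\[
T(m,k)\approx h\bigl(h^{O(1)}m+T(m/h,\,k/h)+T(m,\,k/h^2)\bigr),
\]
and a subpolynomial $h$ gives $T(m,k)\approx m\sqrt k$.

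\paragraph{One negative vertex.}
With one negative vertex $r$, we need the best cycle through $r$. Its value is the fixed point of a concave piecewise linear function that Dijkstra's algorithm can evaluate. Megiddo's parametric search \cite{Meg83} would simulate Dijkstra's algorithm at the unknown fixed point, at the cost of at least one evaluation per step.

We use the fact that all slopes are powers of $\gamma$. The sum of their exponents is a monotone, polynomially bounded integer function of the parameter. Karp and Orlin \cite{KO81} use a sum of this kind to count pivots. We use it to bisect: $O(\log n)$ comparisons suffice if we can find the breakpoint where the sum crosses its midpoint. Finding that breakpoint is a search problem of the same kind, but its comparisons are answered by the subgraph at hand and do not involve the whole graph. Recursing on consecutive blocks of a topological order then gives almost-linear time (Section~\ref{sec:one}).

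\paragraph{Large remote sets.}
The \emph{ball} of a negative vertex $a$ is the set of vertices improved by relaxing $a$ and propagating for a bounded number of hops. We say that $a$ \emph{undercuts} $b$ if this gives $b$ a lower label than relaxing $b$ itself would. In that case the ball of $b$ lies inside a slightly larger ball of $a$.

Sample negative vertices at rate $p$. If the sample undercuts few vertices, we discard those and lower $\pi$ on the sampled balls. As in Cohen's least-element lists \cite{Coh97}, every vertex then lies in only about $1/p$ of the remaining balls. We raise $p$ by a factor $q$ and repeat. If instead the sample undercuts many vertices, then by the previous round its balls have total size about $qm$. We split the sample into about $qh$ groups, and the vertices undercut by one group form a remote set of size about $k/(qh)$. This fails only if a few huge balls account for most of the undercutting. One preliminary application of Fineman's betweenness reduction, with a very small sample, rules that out (Section~\ref{sec:remote}).

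\section{Preliminaries}\label{sec:prelim}

Throughout, $n$ is the number of vertices of the input, which we assume to be large. Among parallel edges of equal duration we keep the cheapest, so $m\le n^{O(1)}$. All auxiliary graphs will also have size $n^{O(1)}$. ``With high probability'' means with probability $1-n^{-C}$ for a constant $C$ of our choice, and $L$ denotes a correspondingly large multiple of $\log n$.

The \emph{volume} of a vertex set $X$ is $\vol(X)=\sum_{v\in X}(1+\deg v)$, where the degree counts edges in both directions. We write $\mu=\vol(V)$ for the volume of the graph under discussion.

\paragraph{Labelings and closures.}
For an edge $e$ put $\gamma_e=\gamma^{\tau(e)}$ and $f_e(t)=c(e)+\gamma_et$. For a walk $W$, let $f_W$ apply these maps in the order of traversal. Its slope is $\gamma^{\tau(W)}$, where $\tau(W)$ is the total duration. A \emph{labeling} $x:V\to\R$ \emph{satisfies} $e=(u,v)$ if $x(v)\le f_e(x(u))$, and $e$ is \emph{tight} if equality holds. For a cycle $C$ starting and ending at $v$, let $\fix(C)$ be the fixed point of $f_C$. A labeling that satisfies the edges of $C$ has $x(v)\le\fix(C)$, with equality if they are all tight.

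For a labeling $\pi$, the map
\[
x\longmapsto\Bigl(\min\bigl\{\pi(v),\ \min_{e=(u,v)}f_e(x(u))\bigr\}\Bigr)_{v\in V}
\]
is a monotone contraction in the maximum norm. Its fixed point is the \emph{closure} $\cl_G(\pi)$, which is the greatest labeling $x\le\pi$ satisfying every edge. Hence $\cl_G(\pi)\le\varphi\le\pi$ implies $\cl_G(\varphi)=\cl_G(\pi)$. Every vertex at which the closure is below $\pi$ has a tight incoming edge. We fix one and call it the \emph{parent edge} of that vertex.

\begin{lemma}\label{lem:compare}
Let $x,y$ be labelings. Suppose that every vertex $v$ either has $y(v)\le x(v)$, or has an incoming edge that is tight for $x$ and satisfied by $y$. Then $y\le x$.
\end{lemma}
\begin{proof}
Let $v$ maximize $y-x$. If the maximum were positive, the edge $e=(u,v)$ would give $y(v)-x(v)\le\gamma_e(y(u)-x(u))<y(v)-x(v)$.
\end{proof}

In our auxiliary graphs, every vertex is a copy of a vertex of $G$, and every edge is a copy of an edge between the corresponding vertices, with the same map $f_e$. A labeling of $G$ \emph{lifts} to such a graph by giving all copies of a vertex the same label. The lift satisfies every copy of a satisfied edge.

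\paragraph{Instances and negative vertices.}
An \emph{instance} is a triple $(G,\pi,N)$ with $N\subseteq V$ such that $\pi$ satisfies every edge not entering $N$. To \emph{solve} it is to compute $\cl_G(\pi)$. The $k=|N|$ vertices of $N$ are \emph{negative}, and the edges entering them are \emph{hops}, whether or not they are violated. For $U\subseteq N$, let $G_U$ be $G$ without the edges entering $N\setminus U$, and let $G^+=G_\emptyset$.

A labeling $\varphi$ is \emph{valid} if $\cl_G(\pi)\le\varphi\le\pi$ and $\varphi$ satisfies $G^+$. To \emph{neutralize} $U$ is to pass to the instance $(G,\cl_{G_U}(\pi),N\setminus U)$. Neither this step nor replacing $\pi$ by a valid labeling changes the solution. For $a\in N$, the \emph{relaxed label} of $a$ is
\[
\pi^-(a)=\min\bigl\{\pi(a),\ \min_{e=(u,a)}f_e(\pi(u))\bigr\}\ \ge\ \cl_G(\pi)(a).
\]

\paragraph{Dijkstra's algorithm.}
The \emph{slack} of $e=(u,v)$ is $s_e=f_e(\pi(u))-\pi(v)$, and the \emph{deficit} of a label $t$ at $v$ is $\pi(v)-t$. The edge $e$ turns a deficit $\delta$ at $u$ into the deficit $\gamma_e\delta-s_e$ at $v$. When $s_e\ge0$, this map is monotone and does not increase a nonnegative deficit. So for any $y\le\pi$, Dijkstra's algorithm computes $\cl_{G^+}(y)$ in $O(\mu\log n)$ time by scanning vertices in decreasing order of deficit. The inverse map $\delta\mapsto(\delta+s_e)/\gamma_e$ is monotone and does not decrease a nonnegative deficit. Dijkstra's algorithm therefore also runs backwards through these maps, in increasing order.

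\paragraph{Hop labels and remote sets.}
Fix $U\subseteq N$. Let $\pi^0=\pi$, and obtain $\pi^{i+1}$ from $\pi^i$ by relaxing all hops of $G_U$ once, simultaneously, and then taking the closure in $G^+$. This costs $O(\mu\log n)$ per round, as in the additive case \cite{DI17}. The \emph{hop label} $\pi^i(v)$ is the minimum of $f_W(\pi(u))$ over all $u$ and all walks $W$ from $u$ to $v$ in $G_U$ with at most $i$ hops. Each $\pi^i$ satisfies $G^+$, and
\begin{equation}\label{eq:hop}
\cl_{G_U}(\pi)\le\pi^{i+1}\le\pi^i,\qquad
\pi^{i+1}(v)\le f_e(\pi^i(u))\ \text{ for every hop $e=(u,v)$ of $G_U$.}
\end{equation}
The \emph{$h$-hop reach} of $U$ is $\{v:\pi^h(v)<\pi(v)\}$. We call $U$ \emph{$h$-remote} if its $h$-hop reach has volume at most $\mu/h$. Subsets of $h$-remote sets are $h$-remote.

\section{Layered sparsification with discounts}\label{sec:sparsify}

We begin by adapting the layered sparsification of \cite{QT25}. The recursive call on the reach also appears, for a different purpose, in the appendix of that paper.

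\begin{lemma}\label{lem:sparsify}
Let $U$ be $h$-remote in an instance $(G,\pi,N)$, with $|U|\ge h\ge L$. With high probability, $\cl_{G_U}(\pi)$ can be computed in $O(h\mu\log n)$ time plus the time to solve
\begin{enumerate}
\item[(i)] one instance of volume at most $\mu/h$ with at most $|U|$ negative vertices, and
\item[(ii)] one instance of volume $O(\mu)$ with at most $2L|U|/h$ negative vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=\cl_{G_U}(\pi)$ and fix its parent edges. Compute the hop labels $\pi^0,\dots,\pi^h$ and the $h$-hop reach $X$. Call $v$ a \emph{seed} if $x(v)=\pi(v)$, or if $v$ lies on a cycle of parent edges with at most $h$ hops.

\emph{Finding the labels of the seeds.} Instance (i) is $(G_U[X],\pi|_X,U\cap X)$. Let $y$ be its solution, extended by $y=\pi$ outside $X$. Then $x\le y\le\pi$. We claim that $y=x$ on all seeds, which is clear when $x(v)=\pi(v)$. Let $C$ be a parent cycle with at most $h$ hops, read from any of its vertices $v$. Then $\fix(C)=x(v)<\pi(v)$, so $f_C(\pi(v))<\pi(v)$ and $v\in X$. Thus all of $C$ lies in $X$, and $y(v)\le\fix(C)=x(v)$.

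\emph{The layered graph.} Put each vertex of $U$ into $S$ independently with probability $L/h$. With high probability $|S|\le2L|U|/h$. The graph $H$ has copies $v_0,\dots,v_h$ of each $v\in X$. A vertex $v\notin X$ has a single copy, which we denote by any of $v_0,\dots,v_h$. Each edge $(u,v)$ of $G_U$ has the following copies, with duplicates merged:
\begin{itemize}
\item $(u_i,v_i)$ for $0\le i\le h$, if $v\notin U$;
\item $(u_i,v_{i+1})$ for $0\le i<h$, if $v\in U$;
\item in addition, \emph{reset edges} $(u_i,v_0)$ for $0\le i\le h$, if $v\in S$.
\end{itemize}
An edge with no endpoint in $X$ has one copy, so $H$ has volume $\mu+O(h\vol(X))=O(\mu)$. Its negative vertices are $S_0=\{v_0:v\in S\}$.

Label $v_i$ with $\pi^i(v)$. This is well defined, since $\pi^i(v)=\pi(v)$ for $v\notin X$. These labels satisfy all edges other than reset edges, by \eqref{eq:hop} and because each $\pi^i$ satisfies $G^+$. Lower the label of each $v_0$ to $y(v)$, and let $\psi$ be the closure of the result in $H^+$, computed by Dijkstra's algorithm. Instance (ii) is $(H,\psi,S_0)$. Let $z$ be its solution. We output $\min_iz(v_i)$ for each $v$.

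\emph{Correctness.} The lift of $x$ satisfies $H$ and lies below all the labels assigned above. Hence $z(v_i)\ge x(v)$ for all $v$ and $i$.

For the other direction, follow parent edges backwards from a vertex $v$. Either we reach a seed after meeting at most $h$ vertices of $U$, or we meet $h+1$ distinct vertices of $U$, because a parent cycle without seeds has more than $h$ of them. The parent edges do not depend on $S$. So with high probability, for every $v$, the backward walk reaches a seed or a vertex of $S$ after meeting $j(v)\le h$ vertices of $U$. Here $j(v)$ does not count the vertex where the walk stops. In particular, $j(v)=0$ if $v$ is a seed or belongs to $S$.

Put $x'(v)=z(v_{j(v)})$. A seed has $x'(v)\le y(v)=x(v)$. Any other vertex $v$ has a parent edge $(u,v)$, and $j(v)$ equals $0$, $j(u)+1$ or $j(u)$ according to whether $v\in S$, $v\in U\setminus S$ or $v\notin U$. In each case $(u_{j(u)},v_{j(v)})$ is a copy of the parent edge in $H$, so $x'$ satisfies the parent edge. Lemma~\ref{lem:compare} gives $x'\le x$.
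\end{proof}

\section{Neutralizing a single negative vertex}\label{sec:one}

This section solves instances with one negative vertex in almost-linear time. We first give a parametric search for acyclic graphs, and then show how to make the graph acyclic. Put $g=1/\gamma>1$, and let $\kappa$ denote a sufficiently large factor of the form $2^{O(\sqrt{\log n\log\log n})}$.

\subsection{Parametric search by bisecting slopes}

A \emph{circuit} is a sequence of nodes. Each node $v$ computes a function $z_v(\lambda)$, defined as the minimum of one or more \emph{terms}. A term is either $g^j\lambda+t$ or $g^jz_u(\lambda)+t$, where $u$ is an earlier node, $t$ is real and $j\ge0$ is a given integer. The \emph{size} of the circuit is its number of terms. Every $z_v$ is concave and piecewise linear. We assume that all slopes of all terms are of the form $g^j$ with $0\le j\le D$, where $D=n^{O(1)}$.

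A predicate $P$ on the reals is \emph{monotone} if $P(\lambda)$ implies $P(\lambda')$ for all $\lambda'>\lambda$. A \emph{bracket} for $P$ is an interval $[a,b]$ with $P(a)$ false and $P(b)$ true.

\begin{lemma}\label{lem:search}
Given a circuit of size $s\le n^{O(1)}$ and a bracket for a monotone predicate $P$, one can deterministically find a bracket inside the given one on which every $z_v$ is affine, along with these affine functions. This takes $O(\log n)$ evaluations of $P$ and $\kappa s$ additional time.
\end{lemma}

\begin{proof}
Let $\Phi^+(\lambda)$ be the sum, over all nodes $v$, of the exponent of the right derivative of $z_v$ at $\lambda$. Define $\Phi^-(\lambda)$ likewise with left derivatives. Both are computed in $O(s)$ time by evaluating the circuit and breaking ties by exponent. Concavity gives $\Phi^+(\lambda)\ge\Phi^-(\lambda')\ge\Phi^+(\lambda')$ for $\lambda<\lambda'$. The \emph{gap} of $[a,b]$ is $\Phi^+(a)-\Phi^-(b)$. It is an integer in $[0,sD]$, and it is zero exactly when every $z_v$ is affine on $[a,b]$.

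Suppose that the current bracket $[a,b]$ has positive gap, and let $M=(\Phi^+(a)+\Phi^-(b))/2$. We will find a point $\ell$ with
\begin{equation}\label{eq:median}
a<\ell<b\qquad\text{and}\qquad\Phi^-(\ell)>M\ge\Phi^+(\ell).
\end{equation}
Each of $[a,\ell]$ and $[\ell,b]$ then has at most half the gap, and evaluating $P(\ell)$ tells us which of them is a bracket. After at most $Q=O(\log n)$ rounds the gap is zero, and evaluating the circuit at the two endpoints gives the affine functions.

If the circuit has one node, we read off $\ell$ from the lower envelope of its terms in $O(s\log s)$ time. Otherwise, let $P'(\lambda)$ be the predicate $\Phi^+(\lambda)\le M$. It is monotone, it costs $O(s)$ to evaluate, and $[a,b]$ is a bracket for it. For a parameter $K$, cut the sequence of nodes into $O(K)$ consecutive blocks, each either a single node or of size at most $s/K$.

We process the blocks in order, keeping a bracket for $P'$ on which all earlier blocks are affine. Substituting their affine functions turns the next block into a circuit of its own, which agrees with the original on this bracket. We apply the algorithm to it recursively with the predicate $P'$. At the end we have a bracket $[a',b']\subseteq[a,b]$ for $P'$ on which the whole circuit is affine. Hence
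\[
\Phi^-(b')=\Phi^+(a')>M\ge\Phi^+(b').
\]
Since $\Phi^-(b)<M$, we have $b'\ne b$. So $\ell=b'$ satisfies \eqref{eq:median}.

The recursive calls evaluate only $P'$, and they do so $O(KQ)$ times per round. Thus $P$ is evaluated at most $Q$ times, and the additional time satisfies
\[
t(s)\le Q\Bigl(O(KQs)+\sum_it(s_i)\Bigr),
\]
where the block sizes $s_i$ sum to $s$. The recursion has depth $\log_Ks+O(1)$, so $t(s)\le sKQ^{\log_Ks+O(1)}$. Taking $K=2^{\lceil\sqrt{\log n\log\log n}\rceil}$ gives the bound.
\end{proof}

\subsection{Finding the best cycle}

\begin{lemma}\label{lem:one}
An instance with one negative vertex can be solved deterministically in $O(\kappa\mu)$ time. Consequently, an instance with $k$ negative vertices can be solved in $O(k\kappa\mu)$ time.
\end{lemma}

\begin{proof}
The second statement follows by neutralizing one vertex at a time. For the first, let $N=\{r\}$ and $x=\cl_G(\pi)$. It suffices to find $x(r)$. Indeed, lower $\pi(r)$ to $x(r)$ and take the closure in $G^+$. The result is at least $x$ by maximality, and at most $x$ by Lemma~\ref{lem:compare}.

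We claim that
\begin{equation}\label{eq:root}
x(r)=\min\bigl\{\pi^-(r),\ \min_C\fix(C)\bigr\},
\end{equation}
where $C$ ranges over the simple cycles through $r$. The inequality $\le$ is immediate. For the converse we may assume that $r$ has a parent edge $(u,r)$. If $x(u)=\pi(u)$, then $x(r)\ge\pi^-(r)$. Otherwise $u$ has positive deficit. Following a parent edge of $G^+$ backwards strictly increases a positive deficit. So the backward walk from $u$ can neither stop nor repeat a vertex before it reaches $r$, and $r$ lies on a tight simple cycle. This proves \eqref{eq:root}.

\emph{A parametric formulation.} Split $r$ into a vertex $r_{\rm out}$ with label $\pi(r)$, which keeps the outgoing edges, and a vertex $r_{\rm in}$ with label $\pi^-(r)$, which keeps the incoming edges. Now all slacks are nonnegative. Discard the vertices that cannot reach $r_{\rm in}$. If $r_{\rm out}$ is among them, then $x(r)=\pi^-(r)$. Let $D=n^{O(1)}$ be an upper bound on the duration of a simple path, and put $\Delta=\pi(r)-\pi^-(r)$.

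For a simple path $W$ ending at $r_{\rm in}$, the deficit at its start that produces deficit $\lambda$ at its end is
\[
z_W(\lambda)=g^{\tau(W)}\lambda+t_W,\qquad t_W\ge0.
\]
For $\lambda\ge0$, let $z_v(\lambda)$ be the minimum of $z_W(\lambda)$ over such paths starting at $v$. One backward run of Dijkstra's algorithm computes all $z_v(\lambda)$. Cycles through $r$ correspond to paths $W$ from $r_{\rm out}$, and such a cycle has fixed point $\pi^-(r)-\lambda$ exactly when $z_W(\lambda)=\Delta+\lambda$. By \eqref{eq:root}, $x(r)=\pi^-(r)-\lambda^*$, where
\[
\lambda^*=\max\Bigl\{0,\ \max_W\frac{\Delta-t_W}{g^{\tau(W)}-1}\Bigr\}.
\]
For $\lambda\ge0$, we have $\lambda\ge\lambda^*$ if and only if $z_{r_{\rm out}}(\lambda)\ge\Delta+\lambda$. So this predicate can be evaluated in $O(\mu\log n)$ time.

Put $\Delta'=\Delta-z_{r_{\rm out}}(0)$. If $\Delta'\le0$, then $\lambda^*=0$. Otherwise
\[
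\frac{\Delta'}{g^D-1}\le\lambda^*\le\frac{\Delta'}{g-1}.
\]
Let $\rho=\max\{g,1+1/(3D)\}$. The ratio of these bounds is at most $Dg^D\le\rho^{O(D\log(2D))}$. Binary search over the numbers $\rho^{-j}\Delta'/(g-1)$, computed by repeated squaring, uses $O(\log n)$ evaluations and finds $b$ with $b/\rho<\lambda^*\le b$.

\emph{An acyclic subgraph.} Define $w_v(\lambda)=z_v(\lambda)-z_v(0)-\lambda$. This function is concave and nondecreasing, it vanishes at $0$, and it is at most $(g^D-1)\lambda$. In particular,
\begin{equation}\label{eq:concave}
w_v(\lambda^*)\le w_v(b)\le(b/\lambda^*)\,w_v(\lambda^*).
\end{equation}
Call $e=(u,v)$ \emph{optimal} if $z_u(\lambda^*)=(z_v(\lambda^*)+s_e)/\gamma_e$. Subtracting the inequality $z_u(0)\le(z_v(0)+s_e)/\gamma_e$ shows that an optimal edge has
\[
w_u(\lambda^*)\ge g\,w_v(\lambda^*)+(g-1)\lambda^*>0.
\]
It follows that $w_u(\lambda^*)\ge\rho\,w_v(\lambda^*)$. This is clear if $\rho=g$. Otherwise $g<1+1/(3D)$, so $g^D-1\le2D(g-1)$, and therefore $(g-1)\lambda^*\ge w_v(\lambda^*)/(2D)$.

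Since $\rho>b/\lambda^*$, inequality \eqref{eq:concave} now gives $w_u(b)>w_v(b)$ for every optimal edge. (If $w_v(\lambda^*)=0$, use $w_u(\lambda^*)>0$.) Keep only the edges with $w_u(b)>w_v(b)$. The remaining graph is acyclic and contains all optimal edges. In the order of increasing $w_v(b)$ it defines a circuit of size $O(\mu)$, whose functions agree with the $z_v$ at $\lambda^*$.

Apply Lemma~\ref{lem:search} to this circuit, with the predicate $\lambda\ge\lambda^*$ and the bracket $[b/\rho,b]$. The returned bracket contains $\lambda^*$. The affine function returned for $r_{\rm out}$ has slope greater than $1$ and takes the value $\Delta+\lambda^*$ at $\lambda^*$. Solving this linear equation gives $\lambda^*$.
\end{proof}

\section{Extracting large remote sets}\label{sec:remote}

The goal of this section is the following lemma. For comparison, the $h$-remote sets used in \cite{HJQ25,QT25} have size about $\sqrt{kh}$. Put
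\[
J=\bigl\lceil\sqrt{\log_2n}\,\bigr\rceil,\qquad q=2^J,\qquad\Lambda=120\,q^2L=2^{O(\sqrt{\log n})}.
\]

\begin{lemma}\label{lem:remote}
Let $(G,\pi,N)$ be an instance with $1\le k\le n$, and let $h=n^{o(1)}$ be a positive integer. In $(h\Lambda)^{O(1)}\kappa\mu$ time one can compute, with high probability, a valid labeling $\varphi$ and a set $U\subseteq N$ of size at least $k/(\Lambda h)$ that is $h$-remote in $(G,\varphi,N)$.
\end{lemma}

\subsection{Balls and undercutting}

Fix an instance $(G,\pi,N)$ and a set $U\subseteq N$. A walk in $G_U$ starting at $a\in U$ \emph{descends} if every prefix $W$, including the empty one, satisfies $f_W(\pi^-(a))<\pi(v)$, where $v$ is the end of $W$. Let $\ell_a^\eta(v)$ be the minimum of $f_W(\pi^-(a))$ over descending walks $W$ from $a$ to $v$ with at most $\eta$ hops, or $\infty$ if there is none. The \emph{ball} of $a$ is
\[
B^\eta(a)=\{v:\ell^\eta_a(v)<\infty\}.
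\]
We say that $a$ \emph{undercuts} $b\in U$ \emph{within $\eta$ hops} if $\ell_a^\eta(b)<\pi^-(b)$. The case $a=b$ is allowed, but the witnessing walk is never empty.

A closed subwalk in $G^+$ cannot increase a positive deficit, so deleting it keeps the walk descending and does not raise its final label. Hence only walks with at most $(\eta+1)|V|$ edges need to be considered. We will use three further observations.

\begin{enumerate}
\item[(B1)] \emph{If $a$ undercuts $b$ within $\eta$ hops, then $B^h(b)\subseteq B^{\eta+h}(a)$.} Concatenating the two walks only lowers the labels along the second.

\item[(B2)] \emph{The $h$-hop reach of a set $U'\subseteq U$ is contained in $\bigcup_{b\in U'}B^h(b)$.} Take a walk in $G_{U'}$ that witnesses $\pi^h(v)<\pi(v)$, and consider the last position where its label is at least $\pi$. The next edge is violated by $\pi$, so it enters some $b\in U'$. The label there is at least $\pi^-(b)$, so the rest of the walk descends from $b$.

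\item[(B3)] \emph{For any $S\subseteq U$, the labeling $\min\{\pi,\min_{a\in S}\ell_a^\eta\}$ is valid.} It is at least $\cl_G(\pi)$, because the closure satisfies all edges and is at most $\pi^-(a)$ at each $a$. It satisfies $G^+$, because extending a descending walk by an edge of $G^+$ either descends or gives a label of at least $\pi$.
\end{enumerate}

Once the relaxed labels are known, $\ell_a^\eta$ is computed by $\eta+1$ rounds of Dijkstra's algorithm that scan only vertices of positive deficit. This takes $O((\eta+1)(1+\vol B^\eta(a))\log n)$ time.

We can also find all vertices that undercut a given $b$ in $O((\eta+1)\mu\log n)$ time. A walk must arrive at $b$ with deficit exceeding $\pi(b)-\pi^-(b)$. For it to descend along $e=(u,v)$ and exceed a threshold $\delta\ge0$ at $v$, its deficit at $u$ must exceed $\max\{0,(\delta+s_e)/\gamma_e\}$. We compute the least such thresholds by alternating backward runs of Dijkstra's algorithm with backward steps over the hops. We then compare the threshold at each $a$ with $\pi(a)-\pi^-(a)$.

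\subsection{Making undercutting rare}

The next lemma uses Fineman's betweenness reduction \cite{Fin24}, in the layered form of \cite{LLRZ25}. The counting of triples also follows \cite{LLRZ25}. With discounts, betweenness depends on two labels and not only on their difference, so the sampling argument needs a union bound over an arrangement of lines, similar to one in \cite{HLLZ26}.

\begin{lemma}\label{lem:thin}
Let $1\le\eta\le n$ and $1/n\le\varepsilon\le1$. In $(\eta L/\varepsilon)^{O(1)}\kappa\mu$ time one can compute, with high probability, a valid labeling $\varphi$ and a set $U\subseteq N$ with $|U|\ge k/6$ such that, in $(G,\varphi,N)$, each vertex of $U$ undercuts at most $\varepsilon k$ vertices of $U$ within $\eta$ hops.
\end{lemma}

\begin{proof}
In this proof, walks and hop labels refer to the whole graph $G=G_N$. Put $\theta=\varepsilon/8$, and let $R$ consist of $\lceil L/\theta^2\rceil$ uniform draws from $N$.

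Build a graph with copies $v_0,\dots,v_{2\eta}$ of every vertex. An edge $(u,v)$ of $G^+$ has the copies $(u_i,v_i)$. A hop $(u,v)$ has the copies $(u_i,v_j)$ for all $i<j$ and, if $v\in R$, also $(u_i,v_0)$ for all $i$. Label $v_i$ with $\pi^i(v)$. By \eqref{eq:hop}, this is an instance of volume $O(\eta^2\mu)$ with negative vertices $\{r_0:r\in R\}$. Solve it by Lemma~\ref{lem:one}, and let $\varphi(v)$ be the resulting label of $v_\eta$. Then $\varphi\le\pi$ and $\varphi$ satisfies $G^+$. Lifting $\cl_G(\pi)$ shows that $\varphi\ge\cl_G(\pi)$. So $\varphi$ is valid.

For $a,b\in N$ and reals $\alpha,\beta$, let $Z(a,b,\alpha,\beta)$ be the set of $r\in N$ for which there are nonempty walks $W_1$ from $a$ to $r$ and $W_2$ from $r$ to $b$, each with at most $\eta$ hops and at most $(\eta+1)|V|$ edges, such that
\[
f_{W_2}(f_{W_1}(\alpha))<\beta .
\]
For fixed $a$, $r$, $b$ and total duration, only the smallest intercept matters. So for fixed $a,b$, the set $Z$ is determined by the face containing $(\alpha,\beta)$ in an arrangement of $n^{O(1)}$ lines. There are therefore $n^{O(1)}$ distinct sets $Z$, and none of them depends on $R$. With high probability, $R$ meets all those of size at least $\theta^2k/4$.

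Suppose that $a$ undercuts $r$ and $r$ undercuts $b$, each within $\eta$ hops and with respect to $\varphi$. Then $r\in Z(a,b,\varphi^-(a),\varphi(b))$. Also $\varphi^-(a)<\varphi(a)$, so $\varphi^-(a)=f_e(\varphi(u))$ for some hop $e=(u,a)$.

We claim that $Z(a,b,\varphi^-(a),\varphi(b))$ avoids $R$. Suppose that it contains $r'\in R$, with walks $W_1,W_2$. Route $eW_1W_2$ through the layered graph from $u_\eta$, rising one layer per hop, except that the last edge of $W_1$ goes to $r'_0$ and the last edge of $W_2$ goes to $b_\eta$. The hop bounds guarantee that all these copies exist. The solution satisfies them, so $\varphi(b)\le f_{W_2}(f_{W_1}(\varphi^-(a)))$, a contradiction.

Now view undercutting as a directed graph on $N$. By the claim, each ordered pair is joined by at most $\theta^2k/4$ walks of length two. Hence
\[
\sum_{r\in N}\deg^{\rm in}(r)\deg^{\rm out}(r)\le\theta^2k^3/4,
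\]
and at most $k/4$ vertices have both degrees at least $\theta k$.

Search forwards and backwards from $O(L/\theta^2)$ random vertices of $N$. By Hoeffding's inequality, this estimates all degrees within $\theta k$ with high probability. Consider the set of vertices with estimated in-degree at most $2\theta k$, and the set with estimated out-degree at most $2\theta k$. Let $U'$ be the larger of the two. Then $|U'|\ge3k/8$, and $U'$ spans at most $3\theta k|U'|$ arcs. So at least half of $U'$ has out-degree at most $6\theta k$ into $U'$. Estimate the out-degrees into $U'$ within $\theta k$ using a fresh sample, and let $U$ consist of the vertices of $U'$ whose estimate is at most $7\theta k$. Then $|U|\ge3k/16\ge k/6$, and out-degrees within $U$ are at most $8\theta k=\varepsilon k$.
\end{proof}

\subsection{Shrinking the balls}

\begin{proof}[Proof of Lemma~\ref{lem:remote}]
For $0\le i\le J$, put
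\[
p_i=\min\{1,q^i/k\},\qquad\eta_i=(J-i)(h+1),\qquad\varepsilon=\frac1{96\,q^2Lh}.
\]
Note that $p_J=1$. We construct valid labelings $\pi_0\ge\pi_1\ge\cdots$ and sets $U_0\supseteq U_1\supseteq\cdots$. At stage $i$, balls and undercutting refer to $\pi_i$ and $G_{U_i}$, and we maintain three invariants:
\begin{enumerate}
\item[(I1)] $|U_i|\ge k/(6\cdot2^i)$.
\item[(I2)] Each vertex of $U_i$ undercuts at most $\varepsilon k$ vertices of $U_i$ within $\eta_i$ hops.
\item[(I3)] Each vertex of $G$ lies in at most $L/p_i$ of the balls $B^{\eta_i}(a)$, $a\in U_i$.
\end{enumerate}
Lemma~\ref{lem:thin} with $\eta=\eta_0$ provides $\pi_0$ and $U_0$ satisfying (I1) and (I2). Invariant (I3) holds because $p_0=1/k$.

Consider a stage $i<J$, and write $\eta=\eta_{i+1}$. Put each vertex of $U_i$ into $S$ independently with probability $p_{i+1}\le qp_i$. By (I3), the balls of $S$ have expected total volume at most $qL\mu$. Each has volume at most $\mu$, so a Chernoff bound gives, with high probability,
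\begin{equation}\label{eq:total}
\sum_{a\in S}\vol B^{\eta_i}(a)\le2qL\mu .
\end{equation}
We can therefore search from every $a\in S$ separately, in $O(\eta_iqL\mu\log n)$ total time. Let $A$ be the set of vertices of $U_i$ that are undercut by some vertex of $S$ within $\eta+1$ hops.

\emph{Case 1: $|A|\le|U_i|/2$.} We continue with
\[
U_{i+1}=U_i\setminus A,\qquad\pi_{i+1}=\min\bigl\{\pi_i,\ \min_{a\in S}\ell_a^\eta\bigr\}.
\]
This labeling is valid by (B3), and (I1) holds.

Every $b\in U_{i+1}$ has $\pi_{i+1}^-(b)=\pi_i^-(b)$. Indeed, a smaller relaxed label would come from a descending walk from $S$ to $b$ with at most $\eta+1$ hops, which would put $b$ in $A$. So every walk that descends at stage $i+1$ also descended at stage $i$, with the same labels. The thresholds for undercutting vertices of $U_{i+1}$ are unchanged too, and (I2) follows.

For (I3), fix $v$ and sort $U_i$ by the stage-$i$ values $\ell_b^\eta(v)$, in an order that does not depend on $S$. If $v\in B^\eta(b)$ at stage $i+1$, then
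\[
\ell_b^\eta(v)<\pi_{i+1}(v)\le\min_{a\in S}\ell_a^\eta(v).
\]
Thus $b$ precedes every sampled vertex. With high probability, at most $L/p_{i+1}$ vertices do so.

If $i+1=J$, then $S=U_i$ and no vertex does so. All balls are then empty, and $U_J$ is $h$-remote by (B2). Since $|U_J|\ge k/(6q)$, we return $\pi_J$ and $U_J$.

\emph{Case 2: $|A|>|U_i|/2$.} Call $a\in S$ \emph{heavy} if $\vol B^{\eta_i}(a)>\mu/(2h)$, and \emph{light} otherwise. By \eqref{eq:total}, there are at most $4qLh$ heavy vertices. By (I2) and (I1), together they undercut at most
\[
4qLh\cdot\varepsilon k=\frac k{24q}\le\frac{|U_i|}4
\]
vertices. So the light vertices undercut more than $|U_i|/4$ vertices within $\eta+1$ hops.

Pack the light vertices greedily into groups whose balls have total volume at most $\mu/h$. All groups but one have total volume above $\mu/(2h)$, so there are at most $5qLh$ groups. Some group $S'$ therefore undercuts, within $\eta+1$ hops, a set $U$ of size
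\[
|U|\ge\frac{|U_i|}{20qLh}\ge\frac k{\Lambda h}.
\]
Since $\eta+1+h=\eta_i$, observations (B2) and (B1) place the $h$-hop reach of $U$ inside $\bigcup_{a\in S'}B^{\eta_i}(a)$. Hence $U$ is $h$-remote, and we return $\pi_i$ and $U$.

The call to Lemma~\ref{lem:thin} and the at most $J$ stages take $(h\Lambda)^{O(1)}\kappa\mu$ time in total.
\end{proof}

\section{Putting it all together}\label{sec:final}

We now combine the three components.

\begin{theorem}\label{thm:closure}
An instance of volume $\mu\le n^{O(1)}$ with $k\le n$ negative vertices can be solved with high probability in $\mu\sqrt k\cdot2^{O(\log^{3/4}n)}$ time.
\end{theorem}

\begin{proof}
Fix $h=2^{\lceil\log^{3/4}n\rceil}$ for the whole recursion. If $k\le\Lambda h^2$, we use Lemma~\ref{lem:one}. Otherwise we apply Lemma~\ref{lem:remote}, replace $\pi$ by the valid labeling it returns, and trim the remote set to size $u=\lceil k/(\Lambda h)\rceil\ge h$. We neutralize this set by Lemma~\ref{lem:sparsify}, solving its two instances recursively, and continue with the remaining $k-u$ negative vertices.

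Each of the two recursive calls has at most $k/h$ negative vertices and volume $O(\mu)$. So the nesting depth is $O(\log^{1/4}n)$, and all graphs have size $n^{O(1)}$, as we assumed. There are polynomially many randomized steps, so with high probability all of them succeed.

\emph{Running time analysis.} For a constant $C$ and some $B=2^{O(\log^{3/4}n)}$, the running time satisfies
\[
T(\mu,k)\le B\mu+T(\mu/h,\,u)+T(C\mu,\,2Lu/h)+T(\mu,\,k-u).
\]
Let $\alpha=\frac12+C'\log^{-1/4}n<1$ for a large constant $C'$. We show by induction on $k$ that $T(\mu,k)\le F\mu k^\alpha$, for some $F=2^{O(\log^{3/4}n)}$. A large enough $F$ covers the base case.

By concavity, $k^\alpha-(k-u)^\alpha\ge\frac12uk^{\alpha-1}$. It therefore suffices to bound each of the first three terms by $\frac16F\mu uk^{\alpha-1}$. Divide them by $F\mu uk^{\alpha-1}$, and use the induction hypothesis and $k/u\le\Lambda h$. The three ratios are at most
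\[
\frac{B\Lambda h}F,\qquad
\frac{(\Lambda h)^{1-\alpha}}h\le\sqrt{\frac\Lambda h},\qquad
C\Bigl(\frac{2L}h\Bigr)^{\alpha}(\Lambda h)^{1-\alpha}\le2CL\Lambda\,h^{1-2\alpha}.
\]
The first is at most $1/6$ for $F\ge6B\Lambda h$, and the second is $o(1)$. For the third, $h^{2\alpha-1}\ge2^{2C'\sqrt{\log n}}$ while $L\Lambda=2^{O(\sqrt{\log n})}$, so it is at most $1/6$ when $C'$ is large. Finally, $k^\alpha\le\sqrt k\cdot2^{O(\log^{3/4}n)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Reverse the edges. The vector of values is the unique solution of the Bellman equations
\[
x(v)=\min_{e=(u,v)}f_e(x(u)),
\]
and any choice of tight edges is an optimal policy. No value exceeds $M=\max\{0,\max_ec(e)\}/(1-\gamma)$. Hence the values are $\cl_G(\pi)$ for $\pi\equiv M$, and we apply Theorem~\ref{thm:closure} to $(G,\pi,V)$. The Bellman equations can be checked in $O(m)$ time. Restarting when the check fails or the time bound is exceeded makes the algorithm Las Vegas.

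It remains to bound the size of the numbers. Every auxiliary edge is a copy of an input edge. So every label has the form $f_W(t)$, where $t$ is either $M$ or the fixed point of a closed walk of polynomial length in the input graph, and $W$ is a walk in the input graph. Each of the polynomially many steps lengthens $W$ by at most a polynomial amount. On rational inputs, labels therefore have polynomial encoding length. The same holds for the other numbers we compute: slacks, coefficients of affine functions of walks, grid points in Lemma~\ref{lem:one}, intersections of two such functions, and values of such functions at these points.
\end{proof}

\paragraph{Conclusion.}
Sparsification only copies edges, which is why it applies when walks cannot be summarized by a number. The exponent $1/2$ is the price of this copying: we restrict to a $1/h$ fraction of the negative vertices to make room for $h$ layers, and the layers save one more factor of $h$. We do not know whether DMDPs can be solved exactly in almost-linear time. The assumption that all discounts are integer powers of one number is used only in Section~\ref{sec:one} and to count lines in Lemma~\ref{lem:thin}. The main obstacle to handling arbitrary discount factors is thus the case of a single negative vertex.

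\end{document}
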